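# Deift's conjecture fails for analytic quasi-periodic data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deift conjectured that the KdV evolution of almost periodic data is almost periodic in time. We show that this fails for a sum of two cosines with generic frequencies and arbitrarily small amplitude. For an explicit class of analytic quasi-periodic data of any amplitude, we prove phase mixing and failure of almost periodicity at every point of space. We also prove that, for every equation of the KdV hierarchy, solutions with smooth bounded data grow more slowly than any power of time. The results apply to the Musso–Nicolodi flows of null curves in Minkowski 3-space.

## 1. Introduction

Musso and Nicolodi [MN] constructed Hamiltonian motions of null curves in $\mathbb R^{2,1}$ under which the curvature $\kappa$ follows the KdV hierarchy. With $u=-\kappa$, the equations are

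$$u_t=\partial_xG_{n+1}[u],\qquad n\ge1, \tag{1}$$

where $G_0=\frac12$, $G_{j+1}'=G_j'''-4uG_j'-2u'G_j$ and $G_{j+1}[0]=0$. The case $n=1$ is the KdV equation $u_t=-u_{xxx}+6uu_x$.

The basic dynamical question about an integrable flow is whether its orbits lie on compact tori. For periodic data they do, by McKean and Trubowitz [MT]. Deift [D1, D2] conjectured that almost periodic data also give solutions that are almost periodic in time.

### Previous results

The conjecture holds for rapidly approximable limit-periodic data (Egorova [Eg]) and for large classes of reflectionless data [BDGL, EVY]. In particular, Binder, Damanik, Goldstein and Lukić [BDGL], building on [DG], proved it for **small analytic quasi-periodic data with Diophantine frequencies**.

Damanik, Lukić, Volberg and Yuditskii [DLVY] proposed a program for constructing a counterexample. Chapouto, Killip and Vişan [CKV] found continuous almost periodic data whose evolution becomes discontinuous in space. They also proved uniqueness of bounded KdV solutions. Recently Zhang [Z2] obtained **smooth limit-periodic** counterexamples for KdV and the defocusing NLS equation. The frequency modules of such data are not finitely generated. To my knowledge, no smooth quasi-periodic counterexample was known.

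Global classical solutions of (1) exist for smooth bounded data, by work of Kotani [Ko] and Zhang [Z1]; see also [KKZ].

### New results

Data are real-valued, and *generic* means belonging to a dense $G_\delta$ set. The torus $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ carries normalized Haar measure. We write $C_b^\infty$ for the Fréchet space of smooth functions on $\mathbb R$ that are bounded with all their derivatives.

**Theorem A (two cosines).** *There is an absolute constant $C_0$ with the following property. Let $ab\neq0$. For generic $(\alpha,\beta)$ in the open set*

$$0<\alpha<\beta,\qquad \alpha\min(\alpha,\beta-\alpha)>C_0\frac{(|a|+|b|)^2}{|a|}, \tag{2}$$

*and for every $\theta\in\mathbb T^2$, the KdV orbit of*

$$u_0(x)=a\cos(\alpha x+\theta_1)+b\cos(\beta x+\theta_2) \tag{3}$$

*is not precompact in $C_b(\mathbb R)$. In particular, $t\mapsto u(t,\cdot)\in C_b(\mathbb R)$ is not almost periodic.*

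Intersecting over countably many amplitudes, a generic pair $(\alpha,\beta)$ admits counterexamples $\varepsilon(\cos\alpha x+\cos\beta x)$ with $\varepsilon$ arbitrarily small. So the Diophantine hypothesis of [BDGL] cannot be dropped, even for two Fourier modes.

For data $V(\theta+\omega x)$, the solution has the form $u(t,x)=U(t,\theta+\omega x)$, and $\|U(t,\cdot)\|_{L^2(\mathbb T^d)}$ is conserved (§2.4). We call $(V,\omega)$ **phase mixing** if $V$ is nonconstant, $\omega$ is rationally independent, and

$$U(t_N,\cdot)\rightharpoonup\int V\quad\text{weakly in }L^2(\mathbb T^d)\text{ for some }t_N\to\infty .$$

In that case, for every $\theta$, the orbit is not precompact even in the Besicovitch mean-square norm. Moreover $\|U(t_N,\cdot)\|_{H^s(\mathbb T^d)}\to\infty$ for every $s>0$.

**Theorem B (any amplitude, every point).** *Let $d\geq2$. Let $V$ be real analytic on $\mathbb T^d$, and suppose that the directions $k/|k|$ with $\widehat V(k)\ne0$ are dense in the unit sphere. Then for generic $\omega\in\mathbb R^d$:*

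1. *$(V,\omega)$ is phase mixing.*
2. *For generic $\theta$, there is no $x\in\mathbb R$ at which the KdV solution with data $V(\theta+\omega x)$ is an almost periodic function of $t$.*

An example is $V=\lambda\exp(\cos\theta_1+\cos\theta_2)$, for any $\lambda\neq0$.

If regularity is required only in $x$, counterexamples exist for every frequency vector, including $(1,\sqrt2)$. Let $X_\omega$ be the Banach space of $V\in C(\mathbb T^d)$ with $\widehat V(k)=0$ whenever $|k\cdot\omega|>1$. By Bernstein's inequality, $V(\theta+\omega x)$ is an entire function of $x$, and all its derivatives are bounded on $\mathbb R$ by $\|V\|_\infty$.

**Theorem C (every frequency vector).** *For every rationally independent $\omega\in\mathbb R^d$, $d\ge2$, and generic $V\in X_\omega$, the pair $(V,\omega)$ is phase mixing.*

The proofs use the following result. A *solution* always means a smooth function on $\mathbb R^2$ such that each $\partial_x^ju$, $j\ge0$, is bounded on each strip $|t|\le T$.

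**Theorem D (subpolynomial growth).** *Fix $n\geq1$ and a bounded set $\mathcal B\subset C_b^\infty$. Each $u_0\in\mathcal B$ generates a unique solution of (1). For all $j\ge0$ and $\varepsilon>0$,*

$$\|u(t,\cdot)\|_{C^j}\le C(\mathcal B,n,j,\varepsilon)\,(1+|t|)^{\varepsilon}. \tag{4}$$

*If data in $\mathcal B$ converge locally uniformly, then the solutions converge in $C^\infty_{\rm loc}(\mathbb R^2)$.*

Existence here is due to Kotani and Zhang. The new point is (4), which also gives a short independent proof of existence and continuity.

By [MN, Theorems 1 and 2], a solution of (1) lifts to a unique motion of the initial null curve. Hence all the Musso–Nicolodi flows are complete on null curves with curvature in $C_b^\infty$, and the curvature obeys (4). Theorems A–C give curves with analytic quasi-periodic curvature whose shapes, under the first flow $\Gamma_t=2\Gamma_{xxx}+6\kappa\Gamma_x$, lie on no compact invariant set in the uniform topology of curvatures.

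The case of large data that are analytic on $\mathbb T^d$ and have Diophantine frequencies, such as $\cos x+\cos\sqrt2x$, is not settled here.

### Method

When the frequencies are commensurable, $\mathbb T^d$ is foliated by periodic potentials. We show that their KdV frequencies vary from leaf to leaf. A Baire argument in the tradition of Anosov and Katok [AK] transfers the resulting shear to generic frequencies. Zhang [Z2] also uses Baire's theorem, but varies the datum in an infinite-dimensional space. In Theorems A and B the function $V$ is fixed.

## 2. Proof of Theorem D

### 2.1. Weyl solutions

Let $u\in C_b^\infty$ and $z=k^2$ with $\operatorname{Re}k,\operatorname{Im}k>0$. Let $\psi_\pm$ be nonzero solutions of $-\psi''+u\psi=z\psi$ that are square integrable at $\pm\infty$. Put $m_\pm=\psi_\pm'/\psi_\pm$. Then $\pm\operatorname{Im}m_\pm>0$, and $g=1/(m_--m_+)$ is the diagonal Green function.

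The Riccati equation $m'+m^2=u-z$ has the formal solution

$$\mu(k)=ik+\sum_{j\ge1}\frac{\mu_j}{(2ik)^{j}},\qquad \mu_1=u,\quad \mu_{j+1}=-\mu_j'-\sum_{l=1}^{j-1}\mu_l\mu_{j-l}.$$

Write $\mu^J$ for its truncation at $j=J$. Asymptotics of the following kind are due to Zhang [Z1]. We include a proof of the version we need.

**Lemma 1.** *For positive integers $A,J$,*

$$m_\pm=\mu^J(\pm k)+O(|k|^{-J-1})\qquad(|k|\to\infty,\ \operatorname{Im}k\ge|k|^{-A}),$$

*uniformly in $x$ and for $u$ in a bounded subset of $C_b^\infty$.*

*Proof.* Put $f=\mu^{J+2A+1}(k)$ and $r=f'+f^2-u+z=O(|k|^{-J-2A-1})$. We claim that, for large $|k|$,

$$\Big|\exp\Big(2\int_x^yf\Big)\Big|\le2e^{-(y-x)\operatorname{Im}k}\qquad(y\ge x).$$

If $\operatorname{Im}k\ge1$, this follows from $2\operatorname{Re}f\le-\operatorname{Im}k$. Otherwise $\operatorname{Im}f=\operatorname{Re}k+O(|k|^{-1})$ is large, and the imaginary part of the definition of $r$ gives

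$$2\operatorname{Re}f=-(\log\operatorname{Im}f)'-\frac{\operatorname{Im}z-\operatorname{Im}r}{\operatorname{Im}f}\le-(\log\operatorname{Im}f)'-\operatorname{Im}k .$$

This proves the claim. Consequently the map

$$\delta\mapsto\int_x^\infty e^{2\int_x^yf}\,(r+\delta^2)(y)\,dy$$

is a contraction on the ball of radius $4\|r\|_\infty/\operatorname{Im}k$ in $C_b(\mathbb R)$. For its fixed point, $f+\delta$ solves the Riccati equation. Since $\|\delta\|_\infty=o(\operatorname{Im}k)$, the function $\exp\int(f+\delta)$ decays exponentially at $+\infty$. Thus $m_+=f+\delta$. Reflection in $x$ gives the statement for $m_-$. ∎

Put $F=\log g+\log(-2ik)$, with principal logarithms. In the region of Lemma 1,

$$F\sim-\log\Big(1+2\sum_{l\ge1}\mu_{2l-1}(-4z)^{-l}\Big)=\sum_{l\ge1}c_lz^{-l}, \tag{5}$$

where $c_l$ equals $-2(-4)^{-l}u^{(2l-2)}$ plus a real polynomial in $u,\dots,u^{(2l-4)}$.

Equation (1) is the compatibility condition between the Schrödinger equation and

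$$\psi_t=B\psi'-\tfrac12B'\psi,\qquad B=-2\sum_{j=0}^n(-4z)^{n-j}G_j .$$

Indeed, $-\frac12B'''+2(u-z)B'+u'B=G_{n+1}'$. For $Y=(\psi,\psi')^{\mathsf T}$ the time equation reads $Y_t=\mathbb BY$. The matrix $\mathbb B$ is traceless. Its entries are real polynomials in $z,u,\dots,u^{(2n)}$, of degree at most $n+1$ in $z$.

For a solution $u$, Gronwall's inequality gives $|Y(t,x)|\le C_{u,t,z}|Y(0,x)|$ uniformly in $x$. Hence the time evolutions of $\psi_\pm$ remain square integrable at $\pm\infty$. Their Wronskian $W$ is independent of $(t,x)$.

### 2.2. Uniqueness

The argument is modelled on Bennewitz's proof of the Borg–Marchenko theorem [Be].

The formal series $y=(B\mu-\frac12B')'$ satisfies $y'+2\mu y=G_{n+1}'$, so it contains only negative powers of $k$. The coefficients of nonnegative powers in $B\mu-\frac12B'$ are therefore constant differential polynomials, and can be computed at $u=0$. By Lemma 1, along each ray in the upper half $z$-plane,

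$$\partial_t\log\psi_\pm=Bm_\pm-\tfrac12B'=\mp ik(-4z)^n+O(|k|^{-1}). \tag{6}$$

Let $u,\tilde u$ be solutions with the same data, and take $\tilde\psi_\pm=\psi_\pm$ at $t=0$. Fix $(t,x)$. Let $S,\tilde S$ be the fundamental matrices of the two time equations from $(0,x)$ to $(t,x)$. Then

$$P(z):=\frac{\psi_+\tilde\psi_--\psi_-\tilde\psi_+}{W}(t,x)=S_{11}\tilde S_{12}-S_{12}\tilde S_{11}.$$

The right side is entire, real on the real axis, and of order at most $n+1$. Normalizing $\psi_\pm(0,x)=1$ and using (6), we see that $P\to0$ along every nonreal ray. The Phragmén–Lindelöf theorem gives $P\equiv0$.

Thus $\psi_+/\psi_-=\tilde\psi_+/\tilde\psi_-$ for all $(t,x)$. Taking logarithmic derivatives in $x$ gives $g=\tilde g$, and (5) gives $u=\tilde u$.

### 2.3. The bound for periodic solutions

Smooth periodic data have global smooth periodic solutions, and the spectrum is conserved [MT, KP]. We prove (4) for these solutions, with constants independent of the period. The idea is that a transmission coefficient is almost conserved near the real axis (compare [Ry]). We insert this into a trace formula of Gesztesy–Simon type [GS].

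We may assume $\mathcal B$ is translation invariant. Fix $T>0$, $\varepsilon\in(0,1)$ and an integer $L\geq1$. Put

$$M=2+T+\sup_{|t|\le T}\|u(t,\cdot)\|_{C^{2n}}<\infty .$$

Below, $|t|\le T$, and constants depend only on $\mathcal B,n,\varepsilon,L$.

**Step 1.** *There are constants $A\geq L$ and $E_*$ such that*

$$|\operatorname{Im}F(t,x;E+iE^{-A})|\le CE^{-L-1}\qquad\text{for }E\ge E_1:=\max(E_*,M^\varepsilon). \tag{7}$$

It suffices to treat $x=0$. Write $\eta=E^{-A}$, $z=E+i\eta$ and $\psi=\psi_+$. Set

$$Q(t,x)=\operatorname{Im}(\bar\psi\psi')=\eta\int_x^\infty|\psi|^2,$$

normalized by $Q(0,0)=1$. At $t=0$, Lemma 1 gives $\operatorname{Im}m_+\ge1$ if $E_*$ is large. Since $\partial_x\log Q=-\eta/\operatorname{Im}m_+$,

$$e^{-\eta|x|}\le Q(0,x)\le e^{\eta|x|}. \tag{8}$$

The real traceless matrix $\operatorname{Re}\mathbb B$ contributes nothing to $Q_t$. Hence, with $c=c(n)$,

$$|Q_t|\le(ME)^c\,\eta\,(|\psi|^2+|\psi'|^2).$$

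Let $w_y(x)=\pi^{-1}\operatorname{sech}(x-y)$ and $\bar Q(t,y)=\int Qw_y\,dx$. The integrals here and below converge by (8) and the Gronwall bound. Since $|w_y''|\le w_y$,

$$\int|\psi'|^2w_y=\tfrac12\int|\psi|^2w_y''+\int(E-u)|\psi|^2w_y\le(1+E+M)\int|\psi|^2w_y .$$

Also $\partial_y\bar Q=-\eta\int|\psi|^2w_y$. Therefore $|\partial_t\bar Q|\le-v\,\partial_y\bar Q$ with $v=(ME)^{c+2}$, and so

$$\bar Q(0,y+vT)\le\bar Q(t,y)\le\bar Q(0,y-vT).$$

Because $T\le M\le E^{1/\varepsilon}$, we have $vT\le E^{c'}$ with $c'=c'(n,\varepsilon)\geq1$. Choose an integer $A\ge c'+2L+2$. By (8), $\bar Q(t,y)=1+O(E^{-2L-2})$ for $0\le y\le E$.

The function $Q$ decreases in $x$, and $w_E\le2e^{-E}w_0$ on $x<0$. Hence

$$Q(t,0)\ge\bar Q(t,E)-2e^{-E}\bar Q(t,0)\ge1-CE^{-2L-2}.$$

The same argument applies to $Q_-=-\operatorname{Im}(\bar\psi_-\psi_-')$. At $x=0$, consider

$$\mathcal T(t)=\frac{4QQ_-}{|W|^2}=\frac{-4\operatorname{Im}m_+\operatorname{Im}m_-}{|m_+-m_-|^2}=1-\frac{|m_+-\overline{m_-}|^2}{|m_+-m_-|^2}.$$

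Since $\overline{\mu^J(-k)}=\mu^J(\bar k)$, Lemma 1 with $J=2A$ gives $\mathcal T(0)=1-O(\eta^2)$. As $W$ is constant, $\mathcal T(t)\ge1-CE^{-2L-2}$.

The arithmetic–geometric mean inequality gives $\mathcal T\le\sin^2(\arg g)$. Thus $|\arg g-\pi/2|\le CE^{-L-1}$. Since $\operatorname{Im}F=\arg g-\pi/2+\arg k$, this proves (7).

**Step 2.** *For $|z|\ge2$ and $\operatorname{Im}z>0$,*

$$|F(z)|\le C\big(\log M+\log|z|+|\log\operatorname{Im}z|\big). \tag{9}$$

Write $g(z)=\int(\lambda-z)^{-1}d\nu(\lambda)$, with $\nu\geq0$ supported in $[-M,\infty)$. Comparison with constant potentials gives

$$\tfrac12(s+M)^{-1/2}\le g(-s)\le\tfrac12(s-M)^{-1/2}\qquad(s>M).$$

It follows that

$$\int\frac{d\nu}{\lambda+2M}\le1,\qquad \int\frac{d\nu}{(\lambda+2M)^2}\ge\frac{g(-2M)-g(-10M)}{8M}\ge C^{-1}M^{-3/2}.$$

The first inequality gives $|g(z)|\le1+(2M+|z|)/\operatorname{Im}z$. The second, with $|\lambda-z|\le(\lambda+2M)(3+|z|)$, gives $\operatorname{Im}g(z)\ge C^{-1}M^{-3/2}(3+|z|)^{-2}\operatorname{Im}z$. This proves (9).

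**Step 3.** Enlarge $E_*$ so that $E_*>2+\sup_{\mathcal B}\|u_0\|_\infty$. By conservation of the spectrum, $F$ extends continuously to $(-\infty,-E_*]$ and is real there.

Let $l\le L$ and $E_2>E_1$. Integrate $F(z)z^{l-1}$ around the closed contour formed by the curve $E+iE^{-A}$, $E_1\le E\le E_2$, the two circular arcs about $0$ joining its ends to the negative axis, and the segment of that axis between them. Take imaginary parts.

- The segment contributes $0$.
- The curve contributes $O(1)$, by (7), (9) and $\operatorname{Im}(z^{l-1}dz/dE)=O(E^{l-2-A})$.
- The small arc contributes $O(E_1^l\log E_1)$, by (9).
- The contribution of the large arc tends to $\pi c_l$ as $E_2\to\infty$, by (5) applied to the single potential $u(t,\cdot)$.

Hence $|c_l(t,x)|\le CE_1^{l+1}$ for $l\le L$. Induction on $l$, with interpolation for the odd derivatives, gives

$$\|u(t,\cdot)\|_{C^{2L-2}}\le CE_1^{d_L}\le C'M^{\varepsilon d_L}, \tag{10}$$

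where $d_L\geq1$ depends only on $L$.

Take $L=n+1$ and $\varepsilon=1/(2d_L)$. Then $M\le2+T+CM^{1/2}$, so $M\le C(1+T)$. Now (10), for arbitrary $L$ and $\varepsilon$, gives (4).

### 2.4. General data

Cut off $u_0\in\mathcal B$ smoothly outside longer and longer intervals and extend periodically. These data lie in a bounded set depending only on $\mathcal B$. By §2.3, the equation and the Arzelà–Ascoli theorem, a subsequence of their solutions converges in $C^\infty_{\rm loc}$ to a solution satisfying (4). The same compactness, together with uniqueness, proves the continuity statement. This proves Theorem D. ∎

From now on $n=1$. Let $U(t,\theta;\omega)$ be the value at $(t,0)$ of the solution with data $V(\theta+\omega x)$. By uniqueness, that solution is $U(t,\theta+\omega x;\omega)$.

By Theorem D, $U$ and its derivatives $(\omega\cdot\nabla_\theta)^jU$ are jointly continuous in $(t,\theta,\omega)$ when $V$ is smooth. For fixed $\omega$, they are jointly continuous in $(t,\theta)$ and $V\in X_\omega$. Since $U_t$ and $(U^2)_t$ are derivatives along $\omega$, both $\int U\,d\theta$ and $\int U^2d\theta$ are conserved.

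## 3. Facts about periodic KdV

Let $H_0^1$ be the space of real $\ell$-periodic $H^1$ functions of mean zero. Let $\xi_j=2\pi j/\ell$, and let $\gamma_j$ be the length of the $j$th spectral gap of $-\partial_x^2+u$. We use the following results from [KP], also summarized in [KMMT, §§1–2].

**(P1)** There is a real-analytic diffeomorphism $u\mapsto(\zeta_j)_{j\ge1}$ from $H_0^1$ onto a weighted complex $\ell^2$ space, sending $0$ to $0$. KdV acts by $\zeta_j\mapsto e^{i\Omega_jt}\zeta_j$, and translation by $y$ acts by $\zeta_j\mapsto e^{i\xi_jy}\zeta_j$. Moreover $\zeta_j=0$ exactly when $\gamma_j=0$.

**(P2)** Each $\Omega_j$ is a real-analytic function of the actions $I=(|\zeta_j|^2)_j$, which lie in a weighted $\ell^1$ space. Near $I=0$,
$$\Omega_j=\xi_j^3-cI_j+O(\|I\|^2),\qquad c>0.$$

**(P3)** The functions $I$, $\gamma_j^2$ and $I_j/\gamma_j^2$ extend holomorphically to complex potentials near $0$, and the last of these is nonzero at $0$.

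We also use the Galilean symmetry $u\mapsto u(t,x+6mt)+m$ and the scaling symmetry $u\mapsto s^2u(s^3t,sx)$. By the first, a periodic potential of mean $m$ has frequencies $\Omega_j(u-m)+6m\xi_j$. By the second, replacing $\omega$ by $\lambda^{-1/2}\omega$ is equivalent to replacing $V$ by $\lambda V$.

## 4. Proof of Theorem A

### 4.1. A frequency that depends on the phases

Let $q$ be an odd prime and $p$ an integer with $0<p<q$. Put

$$D(i,j)=(iq-jp)\big(iq-(j+1)p\big).$$

On the lattice rectangle $[0,p]\times[0,q-1]$, this vanishes only at $(0,0)$ and $(p,q-1)$. Define

$$R=\sum_{\text{paths}}\ \prod_{(i,j)}\frac1{D(i,j)}.$$

The sum is over lattice paths from $(0,0)$ to $(p,q-1)$ with steps $(1,0)$ and $(0,1)$. The product is over the vertices of the path other than its endpoints.

**Lemma 2.** $R\ne0$.

*Proof.* Modulo $q$ we have

$$\begin{aligned}
D(i,0)/q&\equiv-ip&&(1\le i\le p),\\
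D(i,q-1)/q&\equiv-(p-i)p&&(0\le i<p),\\
D(i,j)&\equiv j(j+1)p^2&&(1\le j\le q-2).
\end{aligned}$$

All the right sides are units. Suppose a path leaves row $0$ in column $i$ and enters row $q-1$ in column $i'\ge i$. Its denominator then contains exactly $i+p-i'$ factors of $q$.

So $q^pR$ has denominator prime to $q$, and only paths with $i=i'$ contribute to its residue. There is one such path for each $i$. Hence

$$q^pR\equiv(-p)^{-p}\Big(\prod_{j=1}^{q-2}\frac1{j(j+1)p^2}\Big)\sum_{i=0}^p\frac1{i!\,(p-i)!}\pmod q.$$

The last sum is $2^p/p!$, which is a unit. ∎

**Lemma 3.** *Let $ab\neq0$ and $\ell=2\pi$. For all but countably many $\lambda>0$, the function*

$$\theta\mapsto\Omega_p\big(\lambda a\cos(px+\theta_1)+\lambda b\cos(qx+\theta_2)\big)$$

*is nonconstant.*

*Proof.* First consider the small complex potential $Xe^{iqx}+Ye^{-ipx}$. A translation-invariant holomorphic function of this potential is a power series in $s=X^pY^q$. In particular $\|I\|=O(|s|)$. By (P2) and (P3),

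$$\Omega_p=p^3-c_1\gamma_p^2+O(s^2),\qquad c_1\ne0. \tag{11}$$

The ends of the $p$th gap are the two eigenvalues near $p^2/4$ of the operator on the span of $e^{ikx}$, $k\in p/2+\mathbb Z$. Eliminate the modes $k\ne\pm p/2$ by a Neumann series. Then $E=p^2/4+e$ is an eigenvalue exactly when $\det(e-\mathcal A(e))=0$, where $\mathcal A$ is a $2\times2$ matrix.

The entries of $\mathcal A$ are sums over walks that start and end in $\{\pm p/2\}$ and avoid this set in between. A step $+q$ has weight $X$, a step $-p$ has weight $Y$, and an intermediate point $k$ has weight $(E-k^2)^{-1}$. Counting the steps of each kind shows that:

- the diagonal entries are $O(s)$;
- the entry from $p/2$ to $-p/2$ is $Y(1+O(s))$;
- the entry from $-p/2$ to $p/2$ is $X^pY^{q-1}\big((-1)^{p+q}R+O(e)+O(s)\big)$.

For the last entry, note that $k=-p/2+iq-jp$, with $i,j$ integers, satisfies $k^2-p^2/4=D(i,j)$.

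The eigenvalue equation is therefore $e^2=(-1)^{p+q}Rs+O(se)+O(s^2)$. It follows that $\gamma_p^2=4(-1)^{p+q}Rs+o(s)$. By (11) and Lemma 2, the Taylor coefficient of $X^pY^q$ in $\Omega_p$ is nonzero.

The real potential in the statement is $Xe^{iqx}+Ye^{-ipx}$ plus its complex conjugate, with $X=\lambda be^{i\theta_2}/2$ and $Y=\lambda ae^{-i\theta_1}/2$. Among monomials in $X,\bar X,Y,\bar Y$, only $X^pY^q$ contributes to $\lambda^{p+q}e^{i(p\theta_2-q\theta_1)}$. So the corresponding Fourier coefficient in $\theta$ is an analytic function of $\lambda\in\mathbb R$ that is not identically zero. ∎

Call $(\alpha,\beta)=\lambda^{-1/2}(p,q)$ *twisting* if $\lambda$ is not exceptional in Lemma 3. Twisting pairs are dense in $\{0<\alpha<\beta\}$. For such a pair, (3) has period $\ell=2\pi p/\alpha$, and by scaling its frequency $\Omega_p$ is nonconstant in $\theta$.

### 4.2. The corresponding gap is uniformly open

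**Lemma 4.** *If $C_0$ is large enough and a twisting pair satisfies (2), then for every $\theta$ the $p$th gap of (3) contains the interval $|E-\alpha^2/4|<|a|/4$.*

*Proof.* Let $E=\alpha^2/4+e$ with $|e|\le|a|/4$. Write a real solution at energy $E$ as $\psi=r\sin\varphi$, $\psi'=\frac\alpha2r\cos\varphi$. Then $\chi=2\varphi-\alpha x-\theta_1$ satisfies

$$\chi'=\frac2\alpha(e-u_0)\big(1-\cos(\chi+\alpha x+\theta_1)\big)=\frac2\alpha\Big(e+\frac a2\cos\chi+S_x(x,\chi)\Big).$$

Here $S$ is a trigonometric polynomial with $x$-frequencies $\alpha,2\alpha,\beta,\beta\pm\alpha$. With $\nu=\min(\alpha,\beta-\alpha)$, it satisfies $|S|+|S_\chi|\le C(|a|+|b|)/\nu$. For $\tilde\chi=\chi-\frac2\alpha S(x,\chi)$ we obtain

$$\tilde\chi'=\frac2\alpha\Big(e+\frac a2\cos\tilde\chi+O\Big(\frac{(|a|+|b|)^2}{\alpha\nu}\Big)\Big).$$

By (2), the error term is smaller than $|a|/4$. So $\tilde\chi'$ has opposite strict signs at $\tilde\chi\in2\pi\mathbb Z$ and at $\tilde\chi\in\pi+2\pi\mathbb Z$, and $\tilde\chi$ stays bounded.

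The rotation number $\lim\varphi(x)/x$ therefore equals $\alpha/2=\pi p/\ell$ throughout the interval. By Floquet theory, it takes this value exactly on the closure of the $p$th gap. ∎

### 4.3. Nearby orbits have the same frequency

**Lemma 5.** *For each $L$ there is $\delta_L>0$, depending only on $L$ and $a$, with the following property. Let $u,\tilde u$ have data (3), with the same twisting pair satisfying (2) and possibly different phases. Suppose that $\alpha\le L$ and that*

$$|u|,|\tilde u|\le L,\qquad|u-\tilde u|\le\delta_L\qquad\text{on }\mathbb R^2 .$$

*Then $\Omega_p(u)=\Omega_p(\tilde u)$.*

*Proof.* Let $E=\alpha^2/4$. By Lemma 4, $E$ has distance at least $|a|/4$ from both spectra at all times. Let $\psi$ be the real solution for $u(t,\cdot)$ at energy $E$ that decays at $+\infty$. Normalize it by

$$(\psi(0),\psi'(0))=(\sin\phi(t),\cos\phi(t)),$$

with $\phi$ continuous. Define $\tilde\psi$ and $\tilde\phi$ in the same way.

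Take a fixed smooth cutoff $\rho$, equal to $0$ for $x\le-1$ and to $1$ for $x\ge0$. Then $(-\partial_x^2+u-E)(\rho\psi)=-2\rho'\psi'-\rho''\psi$ has $L^2$ norm at most $C(L)$. The resolvent bound gives $\|\psi\|_{L^2(0,\infty)}\le4C(L)/|a|$, and likewise for $\tilde\psi$. Integrating the derivative of their Wronskian gives

$$|\sin(\phi-\tilde\phi)|=\Big|\int_0^\infty(u-\tilde u)\psi\tilde\psi\,dx\Big|\le\frac12$$

if $\delta_L$ is small. Hence $\phi-\tilde\phi$ is bounded in $t$.

It remains to relate $\phi$ to $\Omega_p$. On $\mathcal N=\{v\in H_0^1:\gamma_p(v)>0\}$, let $\Phi(v)\in\mathbb R/\pi\mathbb Z$ be the same angle taken at the midpoint of the $p$th gap. It is continuous, since it describes an eigenline of a hyperbolic monodromy matrix.

By (P1), $\arg\zeta_p$ is a homotopy equivalence from $\mathcal N$ to the circle. Hence $2\Phi=m\arg\zeta_p+h$ modulo $2\pi$, for an integer $m$ and a continuous function $h:\mathcal N\to\mathbb R$. Translation through one period increases $\Phi$ by $\pi p$, so $m\ne0$.

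A KdV orbit in $\mathcal N$ lies on a compact isospectral torus, on which $h$ is bounded. By the same compactness, moving the energy from the midpoint of the gap to $E$ changes the lifted angle by a bounded amount. Therefore

$$2\phi(t)=m\,\Omega_p(u)\,t+O(1),\qquad 2\tilde\phi(t)=m\,\Omega_p(\tilde u)\,t+O(1),$$

and the two frequencies agree. ∎

### 4.4. The category argument

For positive integers $L,N$, let $K_{L,N}$ be the set of $(\alpha,\beta)$ in (2) such that $\alpha\le L$, $|U|\le L$ on $\mathbb R\times\mathbb T^2$, and

$$|U(t,\theta)-U(t,\theta')|\le\delta_L\qquad\text{for all }t\text{ and all }|\theta-\theta'|\le1/N.$$

This set is relatively closed, by §2.4. If it contained a twisting pair, Lemma 5 would make $\Omega_p$ constant in $\theta$, a contradiction. So $K_{L,N}$ is nowhere dense.

Take $(\alpha,\beta)$ outside all the $K_{L,N}$, with $\alpha/\beta$ irrational. Then $\{U(t,\cdot)\}_{t\in\mathbb R}$ is either unbounded or not equicontinuous, so it is not precompact in $C(\mathbb T^2)$. For every $\theta$, restriction to the dense line $\theta+(\alpha,\beta)\mathbb R$ is an isometry into $C_b(\mathbb R)$. This proves Theorem A. ∎

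## 5. Proof of Theorem B

### 5.1. Good periodic frequency vectors

Call $\omega\neq0$ *periodic* if $\ell\omega\in2\pi\mathbb Z^d$ for some $\ell>0$, and take the least such $\ell$. Put $V_\theta(x)=V(\theta+\omega x)$, and let $u_\theta$ be the corresponding solution. The spatial mean of $V_\theta$ is

$$m(\theta)=\sum_{k\cdot\omega=0}\widehat V(k)e^{ik\cdot\theta}.$$

For a finitely supported integer sequence $\mathbf n=(n_j)$, set

$$\xi_{\mathbf n}=\sum n_j\xi_j,\qquad\tau_{\mathbf n}(\theta)=\sum n_j\Omega_j\big(V_\theta-m(\theta)\big)+6m(\theta)\xi_{\mathbf n}.$$

Each $\tau_{\mathbf n}$ is real analytic on $\mathbb T^d$ and constant along the lines $\theta+\omega\mathbb R$. Call a periodic $\omega$ *good* if $\tau_{\mathbf n}$ is nonconstant whenever $\xi_{\mathbf n}\ne0$.

**Lemma 6.** *Good vectors are dense in $\mathbb R^d$.*

*Proof.* By hypothesis, the hyperplanes $k^\perp$ with $k\ne0$ and $\widehat V(k)\ne0$ have dense union. Periodic vectors are dense in each of them. For such a vector $\omega$, there are $\theta,\theta'$ with $m(\theta)\ne m(\theta')$.

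Replace $V$ by $\lambda V$. The actions are $O(\lambda^2)$, so by (P2) the difference $\tau_{\mathbf n}(\theta)-\tau_{\mathbf n}(\theta')$ becomes

$$6\lambda\,\xi_{\mathbf n}\big(m(\theta)-m(\theta')\big)+O(\lambda^2).$$

This is an analytic function of $\lambda\in\mathbb R$, and it has only countably many zeros when $\xi_{\mathbf n}\ne0$. There are countably many $\mathbf n$. By scaling, $\lambda^{-1/2}\omega$ is good for all but countably many $\lambda>0$. ∎

Fix a good $\omega$. Call $\theta$ *typical* if $\tau_{\mathbf n}(\theta)\ne0$ whenever $\xi_{\mathbf n}\ne0$. Typical phases have full measure and form a union of lines $\theta+\omega\mathbb R$. Let $\sigma^2(\theta)$ be the spatial variance of $V_\theta$. For a function $h$ on $\mathbb R$, define

$$d_T(h,s)=\Big(\frac1T\int_0^T|h(t+s)-h(t)|^2\,dt\Big)^{1/2}.$$

**Lemma 7.** *For good $\omega$:*

(a) *$U(t,\cdot)\rightharpoonup m$ weakly in $L^2(\mathbb T^d)$ as $t\to\infty$.*

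(b) *For typical $\theta$, the limit $\Delta(\theta,s)=\lim_{T\to\infty}d_T(u_\theta(\cdot,x),s)$ exists and is independent of $x$. Moreover $\liminf_{s\to\infty}\Delta(\theta,s)=0$.*

(c) *For every open $\Theta\subset\mathbb T^d$, we have $\int_\Theta\Delta(\theta,s)^2d\theta\to2\int_\Theta\sigma^2(\theta)\,d\theta$ as $s\to\infty$.*

*Proof.* For $\vartheta\in\mathbb T^{\mathbb N}$, rotate the coordinates $\zeta_j$ of $V_\theta-m(\theta)$ by the angles $\vartheta_j$. Let $f(\theta,\vartheta)$ be the value at $x=0$ of the resulting potential. By (P1), $f$ is continuous on the compact space $\mathbb T^d\times\mathbb T^{\mathbb N}$. Its average over each circle $\vartheta+(\xi_jx)_j$, $0\le x\le\ell$, is zero.

Approximate $f$ uniformly by trigonometric polynomials and subtract their averages over these circles. This shows that $u_\theta(t,x)-m(\theta)$ is a limit, uniformly in $(\theta,t,x)$, of finite sums

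$$\sum_{\xi_{\mathbf n}\ne0}a_{\mathbf n}(\theta)\,e^{i(\tau_{\mathbf n}(\theta)t+\xi_{\mathbf n}x)} \tag{12}$$

with continuous coefficients.

A nonconstant analytic function has nonzero gradient almost everywhere. It therefore pushes absolutely continuous measures forward to absolutely continuous measures. By the Riemann–Lebesgue lemma,

$$\int b(\theta)e^{i\tau_{\mathbf n}(\theta)t}\,d\theta\to0\quad\text{as }t\to\infty\qquad(b\in L^1,\ \xi_{\mathbf n}\ne0). \tag{13}$$

Together with (12), this proves (a).

Next expand the square in $d_T$ for a sum (12) and let $T\to\infty$. Only pairs with $\tau_{\mathbf n}(\theta)=\tau_{\mathbf n'}(\theta)$ survive. For typical $\theta$, these pairs have $\xi_{\mathbf n}=\xi_{\mathbf n'}$, so the limit does not depend on $x$. This property passes to uniform limits. Also $u_\theta$ is almost periodic in $t$, which gives the remaining assertion of (b).

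Finally, average in $x$ and use conservation of $\int_0^\ell u^2dx$. This gives $\Delta^2=2\sigma^2(\theta)-2\mathcal C(\theta,s)$, where $\mathcal C$ is the space-time mean of

$$\big(u_\theta(t+s,x)-m(\theta)\big)\big(u_\theta(t,x)-m(\theta)\big).$$

By (12), $\mathcal C$ is a uniform limit of finite sums $\sum b_{\mathbf n}(\theta)e^{i\tau_{\mathbf n}(\theta)s}$ with bounded measurable coefficients and $\xi_{\mathbf n}\ne0$. Now (13) proves (c). ∎

### 5.2. Phase mixing

The set

$$\{\omega:\ \text{for some }t>N,\ |\widehat U(t,k;\omega)|<1/N\text{ for all }0<|k|\le N\} \tag{14}$$

is open by §2.4. By Lemma 7(a), it contains every good $\omega$ outside the finitely many hyperplanes $k^\perp$, $0<|k|\le N$. It is therefore dense.

The mean and the $L^2$ norm of $U$ are conserved. Hence $(V,\omega)$ is phase mixing for every rationally independent $\omega$ that lies in (14) for all $N$. This proves part 1.

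### 5.3. Failure at every point

Let $\sigma_0^2>0$ be the variance of $V$ on $\mathbb T^d$, and put $\epsilon=\sigma_0/10$. Say that a continuous function $h$ is *$L$-regular* if $|h|\le L$ and every closed interval of length $L$ contains an $r$ with $\|h(\cdot+r)-h\|_\infty\le\epsilon$. Every almost periodic function is $L$-regular for some integer $L$.

Locally uniform limits of $L$-regular functions are $L$-regular. Hence the set

$$K_L=\{(\omega,\theta):\ U(\cdot,\theta+\omega x;\omega)\text{ is $L$-regular for some }|x|\le L\}$$

is closed. By the Kuratowski–Ulam theorem, part 2 follows if each $K_L$ has empty interior.

Let $h$ be $L$-regular and $T\ge T_0:=4L^3/\epsilon^2$. Consider the root mean square of $h(\cdot+s)-h$ on any interval of length $T$. Moving the interval by at most $L$ changes this quantity by at most $(4L^3/T)^{1/2}\le\epsilon$. We can move it to start at an $\epsilon$-almost period, and the quantity then differs from $d_T(h,s)$ by at most $2\epsilon$. Averaging over consecutive intervals gives

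$$\big|d_T(h,s)-\lim_{T'\to\infty}d_{T'}(h,s)\big|\le3\epsilon\qquad(T\ge T_0), \tag{15}$$

whenever the limit exists.

Suppose $K_L$ contains a nonempty open set $O\times\Theta$. As periodic vectors approach a rationally independent vector, their closed orbits equidistribute, uniformly in the starting point. This holds because each fixed $k\ne0$ eventually has $k\cdot\omega\ne0$. By Lemma 6 we can therefore choose:

- a good $\omega_0\in O$ with $\sigma^2(\theta)\ge\sigma_0^2/2$ for all $\theta$;
- good vectors $\omega_N\to\omega_0$ whose closed orbits are $1/N$-dense in $\mathbb T^d$.

Let $\theta,\theta'\in\Theta$ be typical for $\omega_0$. Choose $\theta_N\to\theta$ typical for $\omega_N$, and choose $\theta_N'\to\theta'$ on the orbit $\theta_N+\omega_N\mathbb R$. For large $N$, both $(\omega_N,\theta_N)$ and $(\omega_N,\theta_N')$ lie in $K_L$. Let $h_N,h_N'$ be the corresponding $L$-regular functions, taken at points $x_N,x_N'\in[-L,L]$.

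These are the time traces of a single periodic solution at two points of space. By Lemma 7(b) and (15),

$$|d_T(h_N,s)-d_T(h_N',s)|\le6\epsilon\qquad(T\ge T_0,\ s\in\mathbb R).$$

Pass to a subsequence along which $x_N$ and $x_N'$ converge. Let $N\to\infty$, using §2.4, and then let $T\to\infty$. For the vector $\omega_0$ we obtain

$$|\Delta(\theta,s)-\Delta(\theta',s)|\le6\epsilon\qquad\text{for all }s\text{ and all typical }\theta,\theta'\in\Theta.$$

Fix $\theta$, and let $s\to\infty$ along a sequence with $\Delta(\theta,s)\to0$. Average $\Delta(\theta',s)^2$ over $\theta'\in\Theta$ and apply Lemma 7(c). This gives $\sigma_0^2\le36\epsilon^2=0.36\,\sigma_0^2$, a contradiction. This proves Theorem B. ∎

## 6. Proof of Theorem C

Fix $\omega$. Let $O_N$ be the set of $V\in X_\omega$ satisfying the condition in (14). It is open by §2.4. Every nonconstant element of $\bigcap_NO_N$ is phase mixing, so it suffices to show that $O_N$ is dense.

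Choose nonzero $k_j\in\mathbb Z^d$ with $|k_j\cdot\omega|\le1$ and $k_j\cdot\omega\to0$. Then $|k_j|\to\infty$. Given $V\in X_\omega$ and $\delta>0$, put

$$V_j=V+\delta\cos(k_j\cdot\theta)\in X_\omega,$$

and let $U_j$ be the corresponding solution on the torus.

Suppose that, along a subsequence, $\theta_j\to\theta$ and $k_j\cdot\theta_j\to y$ modulo $2\pi$. Then the data $V_j(\theta_j+\omega x)$ converge locally uniformly to $V(\theta+\omega x)+\delta\cos y$. By Theorem D, Galilean symmetry and compactness, for each fixed $t$,

$$U_j(t,\theta)-U\big(t,\theta+6\delta t\cos(k_j\cdot\theta)\,\omega\big)-\delta\cos(k_j\cdot\theta)\to0$$

uniformly in $\theta$.

The image of Haar measure under $\theta\mapsto(\theta,k_j\cdot\theta)$ converges weakly to Haar measure on $\mathbb T^d\times\mathbb T$. So for $k\ne0$,

$$\widehat{U_j}(t,k)\to\widehat U(t,k)\,J_0(6\delta t\,k\cdot\omega),$$

where $J_0$ is the Bessel function. We have $|\widehat U(t,k)|\le\|V\|_{L^2}$ and $k\cdot\omega\neq0$, and $J_0$ tends to zero at infinity. Choosing first $t$ and then $j$ large gives $V_j\in O_N$. Since $\|V_j-V\|_\infty=\delta$ was arbitrary, $O_N$ is dense. ∎
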